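# A square-root law for the return times of arbitrary random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f_n$ be the probability that a random walk on $\mathbb Z^d$ first returns to the origin at time $n$. We prove that $\sum_j f_jf_{n-j}\le 2f_n$ for every walk and every $n\ge3$. Consequently, the return time of any walk without zero steps is a random time change of that of simple random walk on $\mathbb Z$. We deduce a two-sided estimate for $f_n$, with absolute constants, that holds for every step distribution. For recurrent walks we show that $f_n$ is regularly varying if and only if $P(S_n=0)$ is, and we find its asymptotics. We also obtain uniform asymptotics for the walk killed on a finite set. No domain of attraction is assumed.

## 1. Introduction

Let $S$ be a random walk on $\mathbb Z^d$, started at $0$, whose steps have characteristic function $\phi$. Let $T=\min\{n\ge1:S_n=0\}$, and put
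$$p_n(x)=P(S_n=x),\qquad u_n=p_n(0),\qquad M_n=\sup_xp_n(x),$$
$$f_n=P(T=n),\qquad r_n=P(T>n),\qquad G_n=\sum_{k=0}^nu_k,\qquad \delta_n=\frac{nu_n}{G_n}.$$
The generating functions $U$ of $(u_n)$ and $F$ of $(f_n)$ satisfy $U=1/(1-F)$. The walk is *strongly aperiodic* if $|\phi|<1$ on $[-\pi,\pi]^d\setminus\{0\}$.

For a set $A$, let $T_A=\min\{n\ge1:S_n\in A\}$ and
$$Q_A^n(x,y)=P_x(S_n=y,\ T_A\ge n).$$

### 1.1 Previous results

Kesten and Spitzer [KS] and Kesten [K] proved ratio limit theorems for general walks. For fixed $x,y$, these reduce the study of $Q^n_A(x,y)$ to first-return probabilities. The asymptotics of $f_n$ itself are known in the following cases.

- Walks on $\mathbb Z$ with mean zero and finite variance, or in the normal domain of attraction of a symmetric stable law (Kesten [K]).
- Planar walks with mean zero and finite variance (Jain and Pruitt [JP]).
- Transient asymptotically stable walks (Doney and Korshunov [DK]).
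- Walks attracted to a stable law of index $1<\alpha<2$. Uchiyama treated normal attraction in [U1], where he raised the problem of weakening that hypothesis, and general attraction in [U2]. Both papers also give the asymptotics of $Q_A^n(x,y)$ uniformly in space.

All of these assume a stable scaling limit. For general recurrent renewal sequences with $u_n$ regularly varying of index $-1$, Alexander and Berger [AB] obtain the asymptotics of local averages of $f_n$. Exact comparisons of return times were recently proved by Hsiau, Tsai and Yao [HTY], within the class of symmetric nearest-neighbour walks.

To my knowledge, the results below are new outside these cases.

### 1.2 Results for every random walk

Let $L_n=\#\{1\le k\le n:S_k=0\}$ and $R_n=\#\{S_0,\dots,S_n\}$. Let $B_n$ be the event that $S_n=0$ and the first $n$ steps are not all zero.

**Theorem 1 (square-root law).** *For every random walk on $\mathbb Z^d$,*
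$$\sum_{j=1}^{n-1}f_jf_{n-j}\le 2f_n\qquad(n\ge3).\tag{1}$$
*Moreover, for each $n$, the quantity $P(L_n=k,\,B_n)/k$ is nonincreasing in $k\ge1$.*

Equality holds in (1) for all nearest-neighbour walks on $\mathbb Z$.

**Corollary 2.**

*(a) Suppose $p_1(0)=0$. Let $2N$ be the return time of simple symmetric random walk on $\mathbb Z$. There are i.i.d. variables $\zeta_i\in\{2,3,\dots,\infty\}$, independent of $N$, such that $T$ has the law of $\zeta_1+\dots+\zeta_N$. In particular, simple random walk on $\mathbb Z$ has the stochastically smallest return time among all such walks.*

*(b) Let $\Psi$ be the characteristic exponent of a real Lévy process with $\int|1+\Psi|^{-1}<\infty$. Let $\Phi(\lambda)=2\pi/\int(\lambda+\Psi)^{-1}$ be the Laplace exponent of its inverse local time. Then $\Phi^2$ is a Bernstein function.*

**Theorem 3.** *For every random walk on $\mathbb Z^d$ and every $n\ge2$,*
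$$2^{-25}\,E[R_n^2;B_n]\ \le\ n^2f_n\ \le\ 4\,E[R_n^2;B_n].\tag{2}$$
*If $u_n>0$, then also*
$$f_n\ \ge\ \frac{(u_n-u_1^n)^3}{2\left(\sum_{k=1}^nu_ku_{n-k}\right)^2}.\tag{3}$$
*In particular, $f_n\asymp u_n/G_n^2$ for every walk with $u_1<1$ that satisfies*
$$M_{\lfloor n/3\rfloor}=O(u_n).\tag{C}$$

Thus the probability that a nontrivial bridge avoids the origin is always comparable to the mean square of $R_n/n$.

### 1.3 Asymptotics for recurrent walks

**Theorem 4.** *Let the walk be recurrent and strongly aperiodic.*

*(a) Each of the relations $u_n\asymp G_n/n$ and $f_n\asymp1/(nG_n)$ is equivalent to*
$$\liminf_n G_{bn}/G_n>1\quad\text{for some integer }b.\tag{P}$$
*They imply (C) and $f_n\asymp r_n/n$.*

*(b) If $r_n$ is regularly varying of index $-\beta<0$, then $\beta\le\frac12$ and*
$$f_n\sim\beta r_n/n,\qquad u_n\sim\beta G_n/n.$$

*(c) The sequence $f_n$ is regularly varying if and only if $u_n$ is. In that case $u_n$ has index $\beta-1$ with $0\le\beta\le\frac12$, and*
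$$f_n\sim\frac{\sin\pi\beta}{\pi\beta}\cdot\frac{u_n}{G_n^2},\tag{4}$$
*where the constant is $1$ when $\beta=0$.*

By the local limit theorem, (4) covers every recurrent, strongly aperiodic walk attracted without centering to a stable law. This includes Cauchy limits, and Gaussian limits with infinite variance in dimensions one and two.

It also covers walks for which the origin is a large deviation. For example, suppose the steps have mean zero and $p_1(\pm x)\sim c_\pm/(x\log x)^2$ with $c_+>c_->0$. Then $S_n$ concentrates near $-(c_+-c_-)n/\log n$, and Berger's local large deviation theorem [Be, Theorem 2.4] gives $u_n\sim c_+/((c_+-c_-)^2n)$. Hence
$$f_n\sim\frac{(c_+-c_-)^2}{c_+\,n\log^2n}.$$

For the killed walk, fix a finite set $A\ni0$. The potential kernel is $a(x)=\sum_k(u_k-p_k(-x))$; put $\bar a(x)=a(x)+a(-x)$. With $z=1-1/n$, define
$$h(x)=1_{x=0}+a(x)-E_xa(S_{T_A}),\qquad h_n(x)=U(z)\,(1-E_xz^{T_A}),$$
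$$\tau(x)=\min\{m\ge1:G_m\ge2\bar a(x)\},\qquad \varepsilon_n(x)=G_n\sqrt{\tau(x)/n}.$$
We will see that $h_n\to h$ pointwise. Hats refer to the dual walk $-S$.

**Theorem 5.** *Let the walk be recurrent and strongly aperiodic. Assume (C) and $n^{3/2}f_n\to\infty$. Then, uniformly over all $x,y\in\mathbb Z^d$,*
$$Q_A^n(x,y)=(1+o(1))f_nh_n(x)\hat h_n(y)+O\!\left(\frac{h_n(x)\varepsilon_n(y)+\varepsilon_n(x)\hat h_n(y)+\varepsilon_n(x)\varepsilon_n(y)}{nG_n}\right),\tag{5}$$
$$Q_A^n(x,y)=(1+o(1))P_x(T_A=n)\,\hat h_n(y)+O\!\left(\frac{\varepsilon_n(y)+\varepsilon_n(0)\hat h_n(y)}n\right).\tag{6}$$
*The hypotheses hold whenever $r_n$ is regularly varying of index $-\beta$ with $0<\beta<\frac12$. In that case, for each $c>0$,*
$$Q_A^n(x,y)\sim h(x)\hat h(y)f_n\tag{7}$$
*uniformly for $\bar a(x)+\bar a(y)=o(G_n)$, $h(x)\ge c(1+\bar a(x))$ and $\hat h(y)\ge c(1+\bar a(y))$.*

Suppose $S_n/c_n$ has a stable limit with $1<\alpha<2$ and jumps of both signs. Then the region in (7) is $|x|+|y|=o(c_n)$, as in [U1, U2]. Formulas (5) and (6) also apply to the Cauchy and Gaussian cases without centering mentioned above. Theorem 5 does not recover Uchiyama's finer estimates on the light side of a spectrally one-sided limit.

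### 1.4 Elementary facts

Decomposing at the last zero gives $\sum_{k\le n}u_kr_{n-k}=1$. Hence
$$r_n\le1/G_n,\qquad\sum_{k\le n}r_k\ge n/G_n.\tag{8}$$

The expected number of zeros among $m+1$ consecutive times is at most $G_m$ times the probability that there is one. Hence, writing $G_t=G_{\lfloor t\rfloor}$,
$$G_n\le\Big\lceil\frac{n+1}{m+1}\Big\rceil G_m,\qquad U(1-1/t)\asymp G_t\quad(t\ge2).\tag{9}$$

Let $m=\lfloor n/3\rfloor$. On $\{T=n\}$, the first $m$ steps have nonzero partial sums, and so do the last $m$ steps read backwards. The remaining steps have a prescribed sum. Therefore
$$f_n\le r_m^2M_m\le9M_m/G_n^2.\tag{10}$$

Karamata's theorems and Potter's bounds are used as stated in [BGT].

## 2. The square-root law

The proof marks a time in an excursion and rearranges the path around the mark into an unconstrained walk. The rearrangement is the classical splitting at the minimum that underlies the Wiener–Hopf factorization [Fe, Ch. XII].

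Order $\mathbb Z^d$ lexicographically. A *word* is a finite sequence of steps $(x_1,\dots,x_n)$, with partial sums $s_0=0,s_1,\dots,s_n$. Its weight is $t_{x_1}\cdots t_{x_n}$, where the $t_x$ are commuting indeterminates. We write $\succeq$ for coefficientwise inequality of formal series. The operator $D$ multiplies each monomial by its degree.

An *excursion* is a nonempty word with $s_n=0$ and $s_k\ne0$ for $0<k<n$. Let $\mathsf F$ be the series of excursions. Then $\mathsf U=1/(1-\mathsf F)$ is the series of words with sum $0$. The series of words with sum $x$ is $\mathsf H_x\mathsf U$, where $\mathsf H_x\succeq0$ counts words that first reach $x$ at their end, and $\mathsf H_0=1$.

A *positive run* of a path is a maximal interval of times on which it is positive. Negative runs are defined likewise.

**Lemma 6.** $D\mathsf F-\mathsf F=\mathsf U\mathsf W$ *for a series* $\mathsf W\succeq\mathsf F-t_0$.

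*Proof.* The left side counts excursions with a marked time $k$, where $0<k<n$. Consider first the marks with $s_k>0$.

Let $[k_-,k_+]$ be the positive run containing $k$. Let $i$ and $j$ be the first times at which $s$ attains its minimum on $[k_-,k]$ and on $[k,k_+]$, respectively. Put $x=s_i>0$ and $y=s_j>0$. Cutting at $i,k,j$ writes the word as $w_1w_2w_3w_4$, with the following properties.

1. The path $w_1$ goes from $0$ to $x$ without returning to $0$. Its last value is strictly smaller than all other values in its last positive run.
2. All partial sums of $w_2$ are nonnegative.
3. The sum of $w_3$ is strictly smaller than all its earlier partial sums.
4. Started at $y$, the path $w_4$ first reaches $0$ at its end. No value in its first positive run is smaller than $y$.

The words $w_2,w_3$ may be empty, and their sums add up to $y-x$.

Conversely, take any four such words with $x,y>0$. Their concatenation is at least $x$ along $w_2$ and at least $y$ along $w_3$, so it is an excursion. If we mark the end of $w_2$, the construction returns the same four words. The decomposition is therefore a bijection.

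The map $(w_2,w_3)\mapsto w_3w_2$ is a bijection from pairs satisfying 2 and 3 onto *all* words. Its inverse cuts a word at its first minimum. So if $\mathsf I_x$ and $\mathsf J_y$ are the series of the words in 1 and 4, the positively marked excursions have series $\mathsf U\mathsf W_+$, where
$$\mathsf W_+=\sum_{x,y>0}\mathsf I_x\mathsf H_{y-x}\mathsf J_y\ \succeq\ \sum_{x>0}\mathsf I_x\mathsf J_x .$$
The last sum counts excursions with a distinguished positive run, cut at the first minimum of that run.

Reversing the order of $\mathbb Z^d$ gives a series $\mathsf W_-$ for the negative marks. Every excursion except the single zero step has at least one run. Hence $\mathsf W=\mathsf W_++\mathsf W_-\succeq\mathsf F-t_0$. ∎

**Proof of Theorem 1.** Put $\mathsf K=2\mathsf F-\mathsf F^2$. Then
$$\mathsf W=(1-\mathsf F)(D\mathsf F-\mathsf F)=\tfrac12D\mathsf K-\mathsf K+\mathsf F .$$
By Lemma 6, $\frac12D\mathsf K-\mathsf K\succeq-t_0$. In degree $n$, the left side is $n/2-1$ times the corresponding part of $\mathsf K$. So $\mathsf K$ has nonnegative coefficients in all degrees $n\ge3$. Substituting $t_x=p_1(x)z$ proves (1).

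In degrees one and two, the definition of $\mathsf K$ gives $\mathsf K\succeq2t_0-t_0^2$. Hence $\frac12D\mathsf K\succeq t_0(1-t_0)$.

Next, $(\mathsf F-t_0)(1-t_0)\succeq0$, because this series counts excursions whose second step exists and is nonzero. Since $\mathsf F^{k-1}-t_0^{k-1}$ is a nonnegative multiple of $\mathsf F-t_0$, we get
$$D\Big(\frac{\mathsf F^k}k-\frac{\mathsf F^{k+1}}{k+1}\Big)=\tfrac12\mathsf F^{k-1}D\mathsf K\ \succeq\ \mathsf F^{k-1}t_0(1-t_0)\ \succeq\ t_0^k(1-t_0).$$
Comparing the coefficients of a monomial that is not a power of $t_0$ gives the following statement.

> **(∗)** Take $n$ steps with sum zero, not all zero, in uniformly random order. Then $P(L_n=k)/k$ is nonincreasing in $k\ge1$.

Conditioning on the multiset of steps finishes the proof. ∎

**Proof of Corollary 2.** (a) Let $K=2F-F^2=\sum k_nz^n$. We have $k_1=0$, $k_2=2f_2$, $k_n\ge0$ for $n\ge3$, and $K(1)\le1$. So $K$ is the generating function of a variable $\zeta\in\{2,3,\dots,\infty\}$. Now use $F=1-\sqrt{1-K}$ and $Es^N=1-\sqrt{1-s}$.

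(b) Let $\Psi_w$ be the exponent of a compound Poisson process on $w\mathbb Z$ with nonzero jumps at rate $q$. Define $\Phi_w$ as in the statement, but integrating over $|\theta|\le\pi/w$. If $K$ is associated with the jump chain, then
$$\Phi_w(\lambda)^2=w^2(\lambda+q)^2\Big(1-K\Big(\frac q{\lambda+q}\Big)\Big)=w^2\lambda^2+w^2\Big[2q\lambda+q^2(1-k_2)-\sum_{n\ge3}\frac{k_nq^n}{(\lambda+q)^{n-2}}\Big].$$
By (a), the bracket is a Bernstein function.

Now take the compound Poisson exponent $m(1-e^{-\Psi/m})$, round its jumps to $w\mathbb Z$ with $w=m^{-2}$, and add $2\epsilon w^{-2}(1-\cos w\theta)$. The resulting $\Psi_w$ tends pointwise to $\Psi+\epsilon\theta^2$ as $m\to\infty$. It satisfies $\operatorname{Re}\Psi_w\ge4\epsilon\theta^2/\pi^2$ on $|\theta|\le\pi/w$.

Let $m\to\infty$ and then $\epsilon\to0$. Dominated convergence applies both times, the second time because $|\lambda+\Psi+\epsilon\theta^2|\ge|\lambda+\Psi|$. So $\Phi^2$ is a pointwise limit of Bernstein functions, and is therefore one. ∎

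## 3. Proof of Theorem 3

We first prove a reverse Hölder inequality for the range.

**Lemma 7.** *Let $R$ be the number of distinct partial sums of $n$ given steps taken in uniformly random order. Then $\|R\|_2\le2^{12}\|R\|_1$.*

*Proof.* Order the steps by independent uniform times $V_i\in[0,1]$. For an interval $I$, let $R(I)$ count the distinct partial sums, including $0$, of the steps with times in $I$. This is monotone and subadditive in $I$. With $N=R([0,\frac14])$, we therefore have $\|R\|_2\le4\|N\|_2$.

Let $\mathcal F_s$ be generated by the variables $V_i1_{V_i\le s}$. Put $Y_s=E[R((\frac12,1])\mid\mathcal F_s]$, and let $\sigma_k$ be the first $s$ with $R([0,s])=k$. On the event $\{\sigma_k\le\frac14\}=\{N\ge k\}$,
$$N-k+1\le R\big((\sigma_k,\sigma_k+\tfrac12]\big).$$
Given $\mathcal F_{\sigma_k}$, the remaining times are independent and uniform on $(\sigma_k,1]$. So the right side has conditional mean $Y_{\sigma_k}$. Since $N^2\le2\sum_{k=1}^N(N-k+1)$, Doob's inequality gives
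$$EN^2\le2E\Big[N\sup_{s\le1/4}Y_s\Big]\le4\|N\|_2\|Y_{1/4}\|_2 .$$
Thus $\|R\|_2\le16\|Y_{1/4}\|_2$.

The variable $H=Y_{1/2}$ is a function of the independent fair bits $1_{V_i>1/2}$. Let $H_J$ be its Fourier–Walsh coefficients. Let $\mathcal G\supset\mathcal F_{1/4}$ reveal those $V_i$ that lie outside $(\frac14,\frac34)$. This reveals each bit with probability $\frac12$, independently of its value. By Bonami's hypercontractive inequality [O, Ch. 9],
$$\|Y_{1/4}\|_2^2\le\|E[H\mid\mathcal G]\|_2^2=\sum_J2^{-|J|}H_J^2\le\|H\|_{3/2}^2 .$$
Finally, $\|H\|_{3/2}\le\|R\|_{3/2}\le\|R\|_1^{1/3}\|R\|_2^{2/3}$. Hence $\|R\|_2^{1/3}\le16\|R\|_1^{1/3}$. ∎

**Lower bounds.** Condition on a multiset of steps as in (∗), and put $q_k=P(L_n=k)/k$. The range $R_n$ is the sum, over $1\le j\le n$, of the reciprocal multiplicity of $S_j$ among $S_1,\dots,S_n$. Invariance under cyclic shifts therefore gives
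$$ER_n/n=E[1/L_n]=\sum_kq_k .$$
By (∗), $q_jq_k\le q_1q_{\max(j,k)}$. Since $\sum kq_k=1$,
$$\Big(\sum_kq_k\Big)^2\le q_1\sum_k(2k-1)q_k\le2q_1 .$$
So, conditionally on the multiset,
$$P(T=n)\ \ge\ \tfrac12(ER_n/n)^2\ \ge\ \tfrac12(EL_n)^{-2}.$$

Lemma 7 and averaging give the lower bound in (2). Jensen's inequality gives $f_n\ge\frac12P(B_n)^3/E[L_n;B_n]^2$ when $P(B_n)>0$. This proves (3), because $P(B_n)=u_n-u_1^n$ and $E[L_n;S_n=0]=\sum_{k=1}^nu_ku_{n-k}$.

**Upper bound.** For $m$ steps in uniformly random order, time reversal gives
$$ER_m=\sum_{k=0}^mP(T>k)\ge(m+1)P(T>m).$$
Take $m=\lfloor n/2\rfloor$. Condition on the multiset of the first $m$ steps, the multiset of the last $m$ steps, and the middle step if there is one. The two blocks are then independently and uniformly ordered.

On $\{T=n\}$, the first block and the reversed last block both have nonzero partial sums. So the conditional probability of $\{T=n\}$ is at most $1_{B_n}(m+1)^{-2}$ times the conditional mean of the product of the two block ranges. Each block range is at most $R_n$. This completes (2).

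**The last assertion.** Under (C), $u_n$ decays at most polynomially, so $u_1^n=o(u_n)$. Also $\sum_ku_ku_{n-k}\le CG_nu_n$. Now apply (3) and (10). ∎

## 4. Returns force a sector condition

From now on the walk is recurrent and strongly aperiodic. Integrals over $\theta$ use normalized Haar measure on the torus. Write
$$\psi=1-\phi,\qquad\phi=(1-\eta)e^{i\omega},\qquad 0\le\eta\le1,\ |\omega|\le\pi,$$
so that $|\psi|\asymp\eta+|\omega|$. The next lemma takes the place of the local limit theorem.

**Lemma 8.** *(i) Each of (P) and (C) implies that, for some constant $C_0\geq 1$,*
$$|1-\phi|\le C_0(1-|\phi|).\tag{S}$$
*(ii) If $u_n$ is regularly varying of index $-1$, then $n\eta\ge c\,\delta_n\sqrt{n|\psi|}$ whenever $n$ is large and $|\psi|\ge1/n$.*

*Proof.* We have $\eta\ge c|\psi|$ when $|\omega|\le\eta$. By strong aperiodicity, the same holds when $|\omega|$ is bounded below. So we may assume that $|\omega|$ is small and $|\omega|>\eta$, and hence $|\omega|\asymp|\psi|$. Put $Z_k=\exp(i\theta\cdot S_k-ik\omega)$, so that $EZ_k=(1-\eta)^k$.

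Fix an integer $b\ge2$ and let $m=\lfloor\pi/(2b|\omega|)\rfloor$. Let $\sigma$ be the first zero of $S$ in $(m,bm]$, or $bm$ if there is none. Such a zero exists with probability at least $1-G_m/G_{bm}$. On that event, $0\le\operatorname{Re}Z_\sigma\le\cos m\omega$. The strong Markov property gives
$$1-bm\eta\le(1-\eta)^{bm}=E\big[(1-\eta)^{bm-\sigma}\operatorname{Re}Z_\sigma\big]\le1-(1-\cos m\omega)\Big(1-\frac{G_m}{G_{bm}}\Big).$$
Hence
$$\eta\ge c_b|\psi|\,(1-G_m/G_{bm}).$$
This proves (S) under (P).

In case (ii), $\delta_n$ is slowly varying and tends to $0$, and $1-G_m/G_{2m}\sim\delta_m\log2$. Since $m\asymp1/|\psi|\le n$, Potter's bound gives $\delta_m\ge c\delta_n\sqrt{m/n}$. This proves (ii).

Finally, assume (C). Take $k=\lceil\pi/(2|\omega|)\rceil$ and write $Z_k=Z'Z''$, where the factors come from the two halves of the path. On $\{S_k=0\}$ we have $1\le|1-Z_k|\le|1-Z'|+|1-Z''|$. Each term on the right has mean at most $\sqrt{2k\eta}$. Conditioning on the corresponding half gives
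$$u_k\le2\sqrt{2k\eta}\,M_{\lfloor k/2\rfloor}\le C\sqrt{k\eta}\,u_k .$$
So $\eta\ge c/k\ge c'|\omega|$. ∎

**Lemma 9.** *Let $I_j(n)=\int|\psi|^j|\phi|^n$ for $0\le j\le2$. Under (S),*
$$I_j(n)\le CG_nn^{-1-j}.\tag{11}$$
*If $u_n$ is regularly varying of index $-1$, then for large $n$*
$$I_j(n)\le C\delta_n^{-2-2j}G_nn^{-1-j}.\tag{12}$$

*Proof.* For $z=1-1/t$ with $t\ge2$,
$$\operatorname{Re}\frac1{1-z\phi}\ge\frac{1-z}{|1-z\phi|^2}.\tag{13}$$
The right side is at least $t/4$ where $|\psi|\le1/t$. Integrating and using (9), we find that $\{|\psi|\le s/n\}$ has measure at most $CsG_n/n$ for all $s\ge1$.

Split the torus into $\{|\psi|\le1/n\}$ and the shells $\{s/2<n|\psi|\le s\}$ for $s=2,4,8,\dots$. If $n\eta\ge c\,\gamma(s)$ on the shell with parameter $s$, then
$$I_j(n)\le CG_nn^{-1-j}\Big(1+\sum_ss^{1+j}e^{-c\gamma(s)}\Big).$$
Take $\gamma(s)=s$ under (S), and $\gamma(s)=\delta_n\sqrt s$ in the second case. ∎

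Let $P_A$ be the transition matrix restricted to $\ell^2(A^c)$.

**Lemma 10.** *Under (S), $\|(I-P_A)^jP_A^n\|\le C_jn^{-j}$ for every set $A$, every integer $j\ge0$ and every $n\ge1$.*

*Proof.* The set $\Sigma=\{w\in\mathbb C:|1-w|\le C_0(1-|w|)\}$ is compact and convex, and it contains the range of $\phi$. For a unit vector $v$ supported on $A^c$, Parseval's identity expresses $\langle P_Av,v\rangle$ as an average of values of $\phi$. So the numerical range of $P_A$ lies in $\Sigma$.

By the Crouzeix–Palencia theorem [CP], $\|q(P_A)\|\le(1+\sqrt2)\sup_\Sigma|q|$ for every polynomial $q$. Take $q(w)=(1-w)^jw^n$. ∎

## 5. Proof of Theorem 4

Put $v_n=nu_n$, and define $\ell_n$ by $\sum\ell_nz^n=zU'/U$. Since $\log U=\sum_kF^k/k$,
$$v=\ell*u,\qquad\ell_n=nE[1/L_n;\,S_n=0]\quad(n\geq1).\tag{14}$$

### Part (a)

If $u_n\ge cG_n/n$, then (P) follows by summation. If $f_n\ge c/(nG_n)$, then
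$$\frac1{G_n}\ge r_n\ge\frac{c'\log b}{G_{bn}},$$
which gives (P) for large $b$.

Now assume (P). By Lemma 8 and (11),
$$M_n\le CG_n/n,\qquad|u_{n+1}-u_n|\le CG_n/n^2.\tag{15}$$
So $\delta_n$ is bounded and $|\delta_{n+1}-\delta_n|\le C/n$. We show that $\liminf\delta_n>0$.

By (15), $E[L_j;S_j=0]\le CG_j^2/j$. Cauchy–Schwarz in (14) then gives $\ell_j\ge c\delta_j^2$. Using $v=\ell*u$ and (9),
$$\delta_n\ge\frac cn\sum_{0<j<n}\delta_j^2\,\delta_{n-j}.\tag{16}$$

Suppose that $\delta_{n_i}\to0$ along some sequence $n_i\to\infty$. Along a subsequence, $\delta_{\lfloor sn_i\rfloor}$ converges locally uniformly on $(0,\infty)$ to a continuous function $g\ge0$ with $g(1)=0$. Let $\mathcal O=\{g>0\}$, an open set.

By (16), $\mathcal O$ is closed under addition. By (P),
$$\sum_{m<k\le bm}\delta_k/k\ge1-G_m/G_{bm}\ge c$$
for large $m$, so $\mathcal O$ meets every interval $[s,bs]$. Thus $\mathcal O$ contains an interval inside $(0,1)$, and also a number smaller than the length of that interval. Hence $1\in\mathcal O$, a contradiction.

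So $u_n\asymp G_n/n$, and (C) follows from (15). Theorem 3 gives $f_n\asymp1/(nG_n)$. Summing this and using (8) gives $r_n\asymp1/G_n$. ∎

### Part (b)

Every nondegenerate walk has $M_n=O(n^{-1/2})$ [Sp, §7], so $G_n=O(\sqrt n)$. By (8), $\beta\le\frac12$.

For $0\le\beta\le\frac12$, Karamata's Tauberian theorem shows that $r_n$ is regularly varying of index $-\beta$ if and only if $G_n$ is regularly varying of index $\beta$. In that case
$$r_nG_n\to\frac{\sin\pi\beta}{\pi\beta}.\tag{17}$$
Since $\beta>0$ here, (P) holds, and hence so does (S).

Take $A=\{0\}$ and $m=\lfloor n/5\rfloor$. In $\ell^2(A^c)$,
$$f_n-f_{n+1}=\big\langle Q_A^{2m}(0,\cdot),\ (I-P_A)P_A^{n-4m}\,Q_A^{2m}(\cdot,0)\big\rangle .$$
By the Markov property at time $m$, $\|Q_A^{2m}(0,\cdot)\|_2\le r_m\|p_m\|_2$. The same bound holds for $Q_A^{2m}(\cdot,0)$ by duality. Since $\|p_m\|_2^2=I_0(2m)$, Lemmas 9 and 10 give
$$|f_n-f_{n+1}|\le Cr_n/n^2.$$
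Hence, for $0<\epsilon<1$,
$$r_n-r_{n+\lfloor\epsilon n\rfloor}=\lfloor\epsilon n\rfloor f_n+O(\epsilon^2r_n).$$
Divide by $\epsilon r_n$, let $n\to\infty$, and then let $\epsilon\to0$. This gives $nf_n/r_n\to\beta$. The same argument with (15) gives $nu_n/G_n\to\beta$. ∎

### Part (c)

For $\beta>0$, both implications and (4) follow from (b) and (17).

If $f_n$ is regularly varying of index $-1$, Nagaev's renewal theorem [N] (see also [AB]) states that $u_n\sim f_n/r_n^2$. So $u_n$ is regularly varying.

It remains to assume that $v_n=nu_n$ is slowly varying and to prove $nf_n\sim r_n^2v_n$. Let $e=1_{\{0\}}-f$, with generating function $1-F$. Then
$$\ell=e*v,\qquad nf_n=(e*e*v)_n .$$

Fix a large $n$, and write $\delta=\delta_n$ and $m=\lfloor\delta^{10}n\rfloor$. Recall that $\delta_n\to0$ and is slowly varying. We use Potter's bound in the following form: for slowly varying $w$ and fixed $\epsilon>0$, eventually
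$$\delta^{\epsilon}\le w_k/w_n\le\delta^{-\epsilon}\qquad(\lfloor\delta^{14}n\rfloor\le k\le n).\tag{18}$$
On $[0,n]$ write $e=e'-g$, where $e'=e1_{[0,m]}$ and $g=f1_{(m,n]}$.

**Step 1: $\|g\|_1\le\delta^{1/2}r_n$ and $\|g\|_\infty\le\delta^{-13}r_n/n$.**

By (18),
$$G_n-G_m\le\delta^{-1/4}v_n\log(n/m)=o(\delta^{2/3})G_n.$$
Since $r$ is slowly varying,
$$1=\sum_{k\le2n}u_kr_{2n-k}\le r_nG_n+Cnu_nr_n\le r_nG_n+C\delta .$$
Therefore $r_m\le1/G_m\le(1+\delta^{1/2})r_n$, which is the first bound. By (10) and (12), $f_k\le C\delta_k^{-2}/(kG_k)$. Together with (18), this gives the second bound.

**Step 2: for every nonnegative slowly varying sequence $w$,**
$$(g*w)_n=o(r_nw_n),\qquad(g*g*w)_n=o(r_n^2w_n).$$

Split the convolution according to whether the index of $w$ exceeds $\delta^{14}n$. Karamata's theorem and (18) give
$$(g*w)_n\le\big(\|g\|_1+2\delta^{14}n\|g\|_\infty\big)\delta^{-1/4}w_n=o(r_nw_n).$$
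Replacing $g$ by $g*g$ multiplies both norms by at most $\|g\|_1\le r_n$.

**Step 3: $(e'*v)_n\sim r_nv_n$ and $(e'*e'*v)_n\sim r_n^2v_n$.**

The generating function of $e'$ is
$$r_m+(1-z)\sum_{j<m}(r_j-r_m)z^j,$$
and $\sum_{j<m}r_j\le Cmr_m$. Let $\nabla$ be the backward difference. By (12),
$$|\nabla^jv_k|\le C\delta^{-7}v_nn^{-j}\qquad(j=1,2;\ n/2\le k\le n).$$
Since $m/n\le\delta^{10}$, the two convolutions equal $r_mv_n(1+O(\delta^3))$ and $r_m^2v_n(1+O(\delta^3))$. Also $r_m\sim r_n$ by Step 1.

**Conclusion.** Steps 2 and 3 give $\ell_n\sim r_nv_n$. So $\ell$ is slowly varying, and Step 2 applies to it. Therefore
$$nf_n=(e'*e'*v)_n-2(g*\ell)_n-(g*g*v)_n\sim r_n^2v_n .$$
With (17), this is (4). ∎

## 6. Proof of Theorem 5

By Lemma 8, (S) holds. We use two facts about recurrent walks from [Sp, §§11–12, 28–29]. The series defining $a$ converges. For $x\ne0$, the expected number of visits to $0$ before hitting $x$ is $\bar a(x)$.

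Throughout, $z=1-1/n$, $g_z(x)=\sum_kz^kp_k(x)$ and $a_z(x)=U(z)-g_z(-x)$.

**Step 1: preliminary estimates.** For $x\ne0$,
$$G_m\le\bar a(x)+P(T_{\{x\}}\le m)\,G_m.$$
This shows that $\bar a(x)\to\infty$ as $|x|\to\infty$, and that $P(T_{\{x\}}\le\tau(x))\ge\frac12$. For $\sigma=T_{\{x\}}\wedge\tau(x)$, Dynkin's formula gives $|1-Ee^{i\theta\cdot S_\sigma}|\le\tau(x)|\psi|$. Taking real parts,
$$|1-e^{i\theta\cdot x}|^2\le4\tau(x)|\psi(\theta)|.\tag{19}$$

Decomposing $g_z(-x)$ at time $T_A$ gives
$$h_n(x)=1_{x=0}+a_z(x)-E_x\big[z^{T_A}a_z(S_{T_A})\big].\tag{20}$$
By Abel's theorem, $h_n(x)\to h(x)$ for each $x$.

Decomposing at the last visit to $A$ gives $\sum_{b\in A}h_n(b)g_z(b)/U(z)=1$. Hence $\sum_{b\in A}h_n(b)\to1$, and likewise for $\hat h_n$.

By (S), $|\psi|\le C_0|1-z\phi|$ and $|1-z\phi|\le C_0\operatorname{Re}(1-z\phi)$. Together with (9) and (13), this gives
$$\int|1-z\phi|^{-1}\le CG_n,\qquad\|g_z\|_2^2\le CnG_n.\tag{21}$$

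**Step 2: the killed resolvent is nearly of rank one.** Let $\xi_x(w)=\sum_{k\ge1}z^kQ_A^k(x,w)$ for $w\notin A$. The Markov property gives
$$(1-z\phi)\sum_{w\notin A}\xi_x(w)e^{i\theta\cdot w}=z\phi\,e^{i\theta\cdot x}-E_x\big[z^{T_A}e^{i\theta\cdot S_{T_A}}\big].$$
Apply (19) to $x$ and to the points of $A$. The right side then equals
$$1-E_xz^{T_A}+O\Big(\sqrt{\tau(x)|1-z\phi|}\Big).$$
Let $\Gamma$ be the restriction of $g_z/U(z)$ to $A^c$. Parseval's identity and (21) give
$$\|\xi_x-h_n(x)\Gamma\|_2\le C\varepsilon_n(x)\sqrt{n/G_n},\qquad\|\Gamma\|_2\le C\sqrt{n/G_n}.\tag{22}$$
By duality, the same bounds hold with hats for $\hat\xi_y(w)=\sum_{k\ge1}z^kQ_A^k(w,y)$.

**Step 3: inversion.** As row and column vectors,
$$\xi_x=z\,p_1(\cdot-x)(I-zP_A)^{-1},\qquad\hat\xi_y=z(I-zP_A)^{-1}p_1(y-\cdot).$$
So we have the exact identity
$$Q_A^n(x,y)=\mathcal B(\xi_x,\hat\xi_y),\qquad\mathcal B(\xi,\xi')=z^{-2}\big\langle\xi,(I-zP_A)^2P_A^{n-2}\xi'\big\rangle .$$
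By Lemma 10, $\|\mathcal B\|\le Cn^{-2}$. Substituting (22) proves (5) with the number $\kappa_n^A=\mathcal B(\Gamma,\hat\Gamma)$ in place of $(1+o(1))f_n$.

**Step 4: $\kappa_n^A\sim f_n$.** For fixed $x,y$, the error term in (5) is $O(n^{-3/2})=o(f_n)$. Taking $A=\{0\}$ and $x=y=0$ gives $\kappa_n^{\{0\}}\sim f_n$. Hence, for fixed $x,y\ne0$,
$$Q_{\{0\}}^n(x,y)=f_n\big(a(x)a(-y)+o(1)\big).\tag{23}$$

For general $A$ and $x,y\notin A$,
$$0\le Q_{\{0\}}^n(x,y)-Q_A^n(x,y)\le\sum_{b\in A\setminus\{0\}}\ \sum_{0<k<n}Q_{\{0\}}^k(x,b)\,Q_{\{0\}}^{n-k}(b,y).$$
Each factor on the right has sum over time at most $\bar a(b)$. Apply (23) to the factor whose time is at least $n/2$. By Theorem 3 and (C), $f_k\asymp f_n$ for $n/2\le k\le n$. With $y=-x$ we obtain
$$\limsup_n\Big|a(x)^2-\frac{\kappa_n^A}{f_n}\,h(x)\hat h(-x)\Big|\le Ca(x),$$
where $C$ does not depend on $x$. Both $h(x)$ and $\hat h(-x)$ equal $a(x)+O(1)$. Letting $a(x)\to\infty$, which Step 1 allows, gives $\kappa_n^A\sim f_n$. This proves (5).

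**Step 5: proof of (6).** We have $\|\xi_x\|_2\le\|g_z\|_2\le C\sqrt{nG_n}$. So (22) gives
$$Q_A^n(x,y)=\hat h_n(y)\,\mathcal B(\xi_x,\hat\Gamma)+O(\varepsilon_n(y)/n).$$
Summing over $y\in A$,
$$P_x(T_A=n)=(1+o(1))\,\mathcal B(\xi_x,\hat\Gamma)+O(\varepsilon_n(0)/n).$$
Combining the two displays proves (6).

**Step 6: proof of (7).** Let $0<\beta<\frac12$. By Theorem 4, (C) holds and $n^{3/2}f_n\to\infty$. By (19) and (11),
$$|a(x)-a_z(x)|\le2\sqrt{\tau(x)}\sum_{k\ge1}\min(1,k/n)\,I_{1/2}(k)\le C\varepsilon_n(x),$$
where the last inequality uses $\beta<\frac12$. Then (20) gives
$$h_n(x)-h(x)=O\big(\varepsilon_n(x)+h_n(x)/G_n\big).$$

By the definition of $\tau$, $G_{\tau(x)}\le2+2\bar a(x)$. If $\bar a(x)=o(G_n)$, this forces $\tau(x)=o(n)$. Potter's bound then gives
$$\varepsilon_n(x)=o(G_{\tau(x)})=o(1+\bar a(x)).$$
In the region of (7) we therefore have $\varepsilon_n(x)=o(h(x))$ and $h_n(x)\sim h(x)$, and likewise for $y$. Since $f_n\asymp1/(nG_n)$, (7) follows from (5). ∎
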